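\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dS}{\mathrm{dS}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bH}{\bar H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cosmic no-hair without symmetry]{A cosmic no-hair theorem without symmetry for spacetimes satisfying timelike Ricci lower bounds}
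\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a version of Wald's cosmic no-hair theorem with no symmetry and no smallness assumption. Consider a spacetime of dimension at least three with positive cosmological constant, whose matter satisfies the weak and strong energy conditions. Suppose it has an expanding compact Cauchy hypersurface which admits no metric of positive scalar curvature. Suppose also that it is future timelike geodesically complete or, more generally, that its future singularities are crushing in a quantitative sense. Then the slices of mean curvature flow grow at the de Sitter rate. Around all but a vanishing fraction of their points, the metric in normal coordinates converges in measure to the de Sitter metric, and the stress-energy tensor tends to zero in measure. The main tool is a monotonicity formula for past cones, which needs only a lower bound on the timelike Ricci curvature.
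\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Brief account on the cosmic no-hair conjecture}
A positive cosmological constant $\Lambda$ accelerates the expansion of the universe. Gibbons--Hawking \cite{GH} and Hawking--Moss \cite{HM} conjectured that it also erases the memory of the initial data. The question is:
\[
\text{``Does an expanding universe with $\Lambda>0$ end up looking like de Sitter space?''}
\]
Some restriction is needed, since the Nariai spacetime expands forever and never does. The main positive results known to us are the following.
\begin{itemize}
\item Wald \cite{Wald} gave an affirmative answer for expanding Bianchi models with matter satisfying the dominant and strong energy conditions. He had to exclude type IX, the only type which allows positive spatial scalar curvature.
\item For specific matter models, the answer is affirmative near solutions which are already known to be asymptotically de Sitter; see Friedrich \cite{Fr}, Ringstr\"om \cite{Ri} and Rodnianski--Speck \cite{RS}.
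\item Andr\'easson--Ringstr\"om \cite{AR} treated large data for the Einstein--Vlasov system in $\mathbb T^3$-Gowdy symmetry.
\item Kleban--Senatore \cite{KS} proposed to study general inhomogeneous cosmologies by mean curvature flow, under a topological condition replacing Wald's. No-hair theorems were obtained in this way by Creminelli--Senatore--Vasy \cite{CSV} in dimension $2+1$, and by Creminelli--Hershkovits--Senatore--Vasy \cite{CHSV} in dimension $3+1$ for spacetimes foliated by two-dimensional orbits of isometries. Both works use the Gauss--Bonnet theorem in an essential way.
\end{itemize}
To our knowledge, Wald's theorem has had no counterpart in dimension $3+1$ or higher which assumes neither symmetry nor smallness.

\subsection*{Brief account on area bounds in cosmological spacetimes}
Let $(M^{n+1},g)$ be a spacetime. Normalize $\Lambda=n(n-1)/2$ and define the stress-energy tensor by $\sT=\Ric-\frac12\mathrm{Scal}\,g+\Lambda g$. The strong energy condition for $\sT$ is then the bound $\Ric(v,v)\ge-n$ on unit timelike vectors.

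Under such a bound, Treude--Grant \cite{TG} proved area and volume comparison theorems for the time separation $\tau_V$ from a hypersurface $V$. Cavalletti--Mondino \cite{CM} proved, in a synthetic setting, that the area of $\{\tau_V=t\}$ divided by $\sinh^nt$ is non-increasing. They also proved a sharp and rigid isoperimetric-type inequality, and applied it to cosmological spacetimes without symmetry.

These are upper bounds, and they raise two questions. When is the maximal rate $e^{nt}$ attained? What is the geometry when it is attained only asymptotically? In Riemannian signature the second question belongs to the theory of Cheeger--Colding \cite{CC}. In Lorentzian signature, the recent almost-splitting theorem \cite{G+} assumes a bound on the sectional curvature. We answer both questions for the slices of mean curvature flow, and the two answers together give the no-hair theorem.

\subsection*{Main results}
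We make the following assumptions throughout.
\begin{itemize}
\item[(A1)] $(M^{n+1},g)$, $n\ge2$, is smooth and globally hyperbolic. It has a compact connected smooth spacelike Cauchy hypersurface $V$ with positive mean curvature.
\item[(A2)] $\Ric(v,v)\ge-n$ for every unit timelike vector $v$.
\item[(A3)] For every $b>0$ there is a smooth temporal function $f$ with the following properties within $J^+(V)\cap\{\tau_V\le b\}$: the sets $\{f\le c\}$ are compact, and the level sets of $f$ have mean curvature at most $-|Df|$ wherever $f$ is large enough.
\end{itemize}
Condition (A3) holds automatically if $M$ is future timelike geodesically complete, because $J^+(V)\cap\{\tau_V\le b\}$ is then compact. It also allows black holes. For instance, near a Schwarzschild singularity the mean curvature inequality holds for $f=-\log r$. It is a form of the strong volume decay condition of Gerhardt \cite{Ge2}.

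Set $\bH(t)=n\coth t$ and choose $t_0>0$ with $H\le\bH(t_0)$ on $V$. Let $(\Sigma_t)_{t\ge t_0}$ be the flow starting from $V$ with future normal speed $H/\bH(t)$. This is mean curvature flow, with the time rescaled so as to approximate proper time. We will see that it exists for all $t$ and that
\[
a(t):=\frac{|\Sigma_t|}{\sinh^nt}\quad\text{decreases to a limit }a_\infty\ge0 .
\]
Let $T$ be the function which equals $t$ on $\Sigma_t$.

The model is the expanding chart of de Sitter space, $\dS=\R\times\R^n$ with $g_\dS=-dt^2+e^{2t}dy^2$ and base point $o=(0,0)$. For $p\in\Sigma_t$, choose a linear isometry $\iota:T_pM\to T_o\dS$ sending the future unit normal of $\Sigma_t$ to $\partial_t$. Let $q$ be chronologically related to $p$ and outside its cut locus, and let $s\mapsto\exp_p(sw)$, $s\in[0,1]$, be the maximizing geodesic joining $p$ to $q$. Set
\[
\Phi_p(q):=\exp_o(\iota w)
\]
whenever the right hand side is defined. Thus $\Phi_p$ identifies normal coordinates. It is an injective local diffeomorphism and preserves the time separation $\tau$ from the base point. For $R>1$ let
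\[
U_R(p):=\{q:\ |T(q)-T(p)|\le R,\ \max(\tau(p,q),\tau(q,p))\ge1/R\},
\]
and define $U_R(o)\subset\dS$ in the same way, using the coordinate $t$.

\begin{definition}\label{D:dS}
A point $p$ is \emph{$(R,\ve)$-de Sitter} if there is a Borel set $B\subset U_R(p)$ in the domain of $\Phi_p$ such that:
\begin{enumerate}
\item[(i)] $\Vol(U_R(p)\setminus B)\le\ve$ and $\Vol(U_R(o)\setminus\Phi_p(B))\le\ve$;
\item[(ii)] $|(\Phi_p)_*g-g_\dS|\le\ve$ on $\Phi_p(B)$, in the norm of $dt^2+e^{2t}dy^2$;
\item[(iii)] $|T-T(p)-t\circ\Phi_p|\le\ve$ on $B$.
\end{enumerate}
\end{definition}

\begin{theorem}[Cosmic no-hair]\label{T:main}
Assume \textup{(A1)--(A3)}. Assume also that $\sT(v,v)\ge0$ for timelike $v$, and that $V$ admits no metric of positive scalar curvature. Then:
\begin{enumerate}
\item $a_\infty>0$, that is, $|\Sigma_t|$ is asymptotic to a positive multiple of $e^{nt}$.
\item For every $R>1$ and $\ve>0$,
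\[
\lim_{t\to\infty}\frac{|\{p\in\Sigma_t:\ p\text{ is $(R,\ve)$-de Sitter}\}|}{|\Sigma_t|}=1 .
\]
\item For every $\ve>0$, the fraction of the volume of $\{t\le T\le t+1\}$ on which $|\sT|>\ve$ tends to zero. The norm is taken in an orthonormal frame adapted to the slices.
\end{enumerate}
\end{theorem}

This follows from two statements in which the only energy condition is (A2).

\begin{theorem}[Exponential growth]\label{T:growth}
Assume \textup{(A1)--(A3)}. Then either $a_\infty>0$, or $J^+(V)$ contains a smooth spacelike Cauchy hypersurface with $0<H<n$.
\end{theorem}

\begin{theorem}[Asymptotic rigidity]\label{T:rigid}
Assume \textup{(A1)--(A3)} and $a_\infty>0$. Then conclusions \textup{(2)} and \textup{(3)} of Theorem \ref{T:main} hold, whatever the topology of $V$.
\end{theorem}

\begin{remark}
\begin{itemize}
\item For $n=3$ the topological hypothesis holds for $\mathbb T^3$, and more generally whenever $V$ has an aspherical prime factor \cite{GL}. The Nariai spacetime, with $V=\mathbb S^1\times\mathbb S^2$, shows that it cannot be dropped.
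\item No equation of state or evolution equation is imposed on the matter.
\item The normalized area measures of $\Sigma_t$, pulled back to $V$ along the flow, converge in total variation. So (2) is also a statement of convergence in probability for a fixed distribution of observers.
\item The result is a no-hair theorem \emph{in measure}. We do not prove convergence along every observer, uniform convergence of the metric, or convergence of the time separation between two points which both differ from $p$. The results quoted above give stronger convergence in their more special settings. Condition (A3) is an assumption on the future, and is somewhat stronger than the crushing condition of \cite{CSV,CHSV}. We do not derive it from the Einstein equations.
\end{itemize}
\end{remark}

\subsection*{Challenges and new ideas}
If $a_\infty>0$, a standard computation shows that the slices become umbilic on average. This says nothing directly about their intrinsic geometry, which could be irregular or collapsed at the scale of the horizon. The tools of \cite{CC} are not at hand: the slices have no Ricci lower bound, we have no doubling property, and the d'Alembertian is not elliptic.

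We instead count maximizing timelike geodesics. The basic observation concerns a foliation with time function $T$, unit normal $\nu$ and lapse at most $1$. Let $Y$ be the unit vector field pointing along the maximizers towards a point $x$. Then the field $\nu+Y$ does not increase the excess $T(x)-T-\tau(\cdot,x)$, which is the analogue of the excess function of Abresch--Gromoll \cite{AG}. In de Sitter space, with $x$ at infinity, $\nu+Y$ is proportional to the static Killing field.

For a suitable foliation, the decrease of the excess compensates exactly for any lack of expansion. This gives a monotonicity formula for past cones (Proposition \ref{P:mono}). The foliation solves a viscous version of the eikonal equation. When the viscosity is small, the monotone quantity concentrates near one geodesic and its initial value is almost Euclidean, much as for Perelman's reduced volume \cite{Pe}. It follows that at all later times Bishop's inequality is almost an equality along most \emph{slow} geodesics. The expansion of the universe then carries this information to geodesics of any bounded speed.

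\section{Preliminaries}

The signature is $(-,+,\dots,+)$ and $D$ is the Levi-Civita connection. We set
\[
\cR(v):=\Ric(v,v)+n\ge0\qquad\text{for unit timelike }v.
\]

\subsection{Spacelike hypersurfaces}
A spacelike hypersurface has future unit normal $\nu$, induced metric $h$, second fundamental form $A=D\nu$ with trace-free part $A^\circ$, and mean curvature $H=\tr A$. The symbols $\nabla$ and $\Delta$ refer to $h$. Under a deformation with velocity $N\nu$,
\begin{equation}\label{E:evol}
\partial_t\,dA=NH\,dA,\qquad D_t\nu=\nabla N,\qquad \partial_tH=\Delta N-N\big(|A|^2+\Ric(\nu,\nu)\big).
\end{equation}
The Gauss equation gives
\begin{equation}\label{E:gauss}
\mathrm{Scal}_h\ge\tfrac{n-1}{n}(n^2-H^2)+2\sT(\nu,\nu).
\end{equation}
We will use the following existence theorem.

\begin{theorem}[Bartnik \cite{Ba}, Gerhardt \cite{Ge1}]\label{T:BG}
Let $S_-$ and $S_+\subset I^+(S_-)$ be compact smooth spacelike Cauchy hypersurfaces. Let $\psi$ be a smooth function on the closed region between them, with $H>\psi$ on $S_-$ and $H<\psi$ on $S_+$. Then this region contains a smooth spacelike Cauchy hypersurface with $H=\psi$.
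\end{theorem}

\subsection{Time separation and Bishop's inequality}
The function $\tau$ is continuous. For each $x$, the function $\tau(\cdot,x)$ is locally Lipschitz on $I^-(x)$ and the cut locus of $x$ has zero volume. The pairs of chronologically related points which are not in each other's cut locus form an open set, on which $\tau$ is smooth. See \cite{BEE,Mc,TG}.

Let $\gamma$ be a timelike geodesic of unit speed. Let $\cA$ be the Jacobi tensor on $\dot\gamma^\perp$ with $\cA(0)=0$ and $\cA'(0)=I$, written in a parallel frame. Define
\[
j(\gamma|_{[0,s]}):=\frac{\det\cA(s)}{\sinh^ns}
\]
if $\gamma(s)$ comes strictly before the cut point of $\gamma(0)$, and $j:=0$ otherwise. Before the cut point, $E:=\cA'\cA^{-1}-\coth s\,I$ is symmetric, and the Riccati equation gives
\begin{equation}\label{E:ric}
(\log j)'=\tr E,\qquad -(\sinh^2s\,\tr E)'=\sinh^2s\,\big(|E|^2+\cR(\dot\gamma)\big).
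\end{equation}
Hence $\tr E\le0$ and $0\le j\le1$. The number $j$ does not depend on the orientation of the segment. It follows that $j$ can only increase when we pass to a subsegment.

Fix $x$. Put $\rho=\tau(\cdot,x)$, and let $Y=D\rho$ be the future unit tangent of the maximizers ending at $x$. Let $dv$ be the hyperbolic measure on the future unit vectors at $x$. In polar coordinates, $d\vol=j\sinh^n\rho\,d\rho\,dv$. On a spacelike hypersurface, away from the cut locus of $x$,
\begin{equation}\label{E:polar}
\cosh\eta\,dA=j\sinh^n\rho\,dv,\qquad\text{where }\cosh\eta=-g(\nu,Y).
\end{equation}
Integrating by parts along the rays, on which $j$ is non-increasing, we get
\begin{equation}\label{E:comp}
\int Y\varphi\,d\vol\le\int n\coth\rho\;\varphi\,d\vol
\end{equation}
for every Lipschitz $\varphi\ge0$ with compact support in $I^-(x)$.

\begin{lemma}\label{L:jacobi}
Let $\gamma:[-b,\ell+b]\to M$ be a timelike geodesic of unit speed with $j(\gamma)\ge1-\omega\ge\frac12$. Then
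\[
\int_0^\ell\cR(\dot\gamma)\,ds\le C\omega,\qquad \Big|\frac{\cA(s)}{\sinh s}-I\Big|\le C\sqrt\omega\quad\text{for }0<s\le\ell,
\]
where $C$ depends only on $n$, $b$ and an upper bound for $\ell$.
\end{lemma}

\begin{proof}
Apply \eqref{E:ric} to the Jacobi tensor which vanishes at $-b$. Since $\int\tr E\ge-2\omega$, we have $-\tr E\le2\omega/b$ at some point of $[\ell,\ell+b]$. Therefore $\int_0^\ell(|E|^2+\cR)\le C\omega$. Multiply this tensor on the right by a constant matrix, to obtain a Lagrange tensor $\mathcal U$ with $\mathcal U(0)=I$. It solves $\mathcal U'=(\coth(s+b)\,I+E)\,\mathcal U$, so
\[
\mathcal U(s)=\frac{\sinh(s+b)}{\sinh b}\big(I+O(\sqrt\omega)\big)\quad\text{on }[0,\ell].
\]
The claim follows from $\cA(s)=\mathcal U(s)\int_0^s(\mathcal U^{\top}\mathcal U)^{-1}$.
\end{proof}

\subsection{The model space}
Consider the geodesic of $\dS$ through $o$ with velocity $\sqrt{1+|P|^2}\,\partial_t+P$, where $P\in\R^n$. At time $-\sigma$ its spatial momentum has norm $\sinh\eta=e^\sigma|P|$. Its length between the times $-\sigma$ and $0$, and the value of $|y|$ at time $-\sigma$, are
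\[
\ell_\sigma(P)=\int_0^\sigma\frac{ds}{\sqrt{1+e^{2s}|P|^2}},\qquad
d_\sigma(P)=\frac{(e^{2\sigma}-1)|P|}{\sqrt{1+e^{2\sigma}|P|^2}+\sqrt{1+|P|^2}} .
\]
The function $d_\sigma$ increases with $|P|$ from $0$ to $e^\sigma-1$, and
\begin{equation}\label{E:model}
d_\sigma^2=2e^\sigma(\cosh\sigma-\cosh\ell_\sigma),\qquad \sinh\ell_\sigma\cosh\eta+\cosh\ell_\sigma=e^\sigma .
\end{equation}
In $\dS$ we have $j=1$ and $dv=dP/\sqrt{1+|P|^2}$. So, for $\chi$ supported in $[0,(e^\sigma-1)^2)$, formula \eqref{E:polar} gives
\begin{equation}\label{E:w}
\int_{\R^n}\chi(|y|^2)\,dy=\int_{\R^n}\chi(d_\sigma^2)\,w_\sigma\,dP,\qquad
w_\sigma:=\frac{e^{n\sigma}\sinh^n\ell_\sigma}{\sqrt{1+|P|^2}\sqrt{1+e^{2\sigma}|P|^2}} .
\end{equation}

\section{Two curvature flows and the monotonicity of the area}

We use two flows with velocity $N\nu$. The first one is
\begin{equation}\label{E:mcf}
N=H/\bH(t),\qquad \Sigma_{t_0}=V .
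\end{equation}
The second one depends on parameters $t_1\ge t_0$ and $0<\kappa\le1/\bH(t_0)$:
\begin{equation}\label{E:visc}
N=\frac1{1+\kappa(\bH(t)-H)},\qquad \Sigma^\kappa_{t_1}=\Sigma_{t_1}.
\end{equation}
For $\kappa=0$, the flow \eqref{E:visc} would produce the level sets of the time separation from $\Sigma_{t_1}$.

\subsection{Existence}
The estimates below follow those of Ecker--Huisken \cite{EH} and Gerhardt \cite{Ge1,Ge2}.

\begin{proposition}\label{P:exist}
Both flows have smooth solutions for all later times. They consist of spacelike Cauchy hypersurfaces and satisfy $H\le\bH(t)$ and $0<N\le1$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} In both cases $N=F(t,H)$ with $F_H>0$. For graphs over $V$ in a splitting $M\cong\R\times V$, this is a scalar parabolic equation, so a solution exists for a short time. By \eqref{E:evol} and (A2),
\[
\partial_tH\le\Delta N-N(H^2/n-n).
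\]
Since $F(t,\bH)=1$ and $\bH'=n-\bH^2/n$, the maximum principle gives $H\le\bH$, and hence $N\le1$. For \eqref{E:mcf}, it also shows that $H$ stays positive.

\textbf{Step 2.} The lapse is at most $1$, so the flow time increases at least as fast as proper time along causal curves. Thus $\tau_V\le t-t_0$ on the slice at time $t$. Fix a final time $b$ and take $f$ as in (A3). At a maximum point of $f$ on a slice, $H$ is at most the mean curvature of the level set of $f$. If the maximum is large, we get $H\le-|Df|$. This is impossible for \eqref{E:mcf}. For \eqref{E:visc} it gives $\partial_tf=N|Df|\le1/\kappa$. So, up to time $b$, the slices stay in a compact set.

\textbf{Step 3.} Let $z=\nu f$. On this compact set, $z\ge z_0>0$ and $|\nabla f|^2=z^2-O(1)$. The normal and the unit tangent vectors have size $O(z)$ in a fixed Riemannian metric. Differentiating, and using the Codazzi equation, we find
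\begin{gather*}
\nabla z=A(\nabla f)+O(z^2),\qquad \Delta f=Hz+O(z^2),\qquad \partial_tz=\langle\nabla N,\nabla f\rangle+O(Nz^2),\\
\Delta z=\langle\nabla H,\nabla f\rangle+|A|^2z+O(|A|z^2+z^3).
\end{gather*}
The quotient $N/F_H$ equals $H$ for \eqref{E:mcf} and $1/\kappa+\bH-H$ for \eqref{E:visc}. In both cases $H\le N/F_H\le C(1+|A|)$. Hence the operator $\cD=F_H^{-1}\partial_t-\Delta$ satisfies
\[
\cD f\ge-Cz^2,\qquad \cD z\le-|A|^2z+C(|A|z^2+z^3).
\]
Suppose that $\log z-\lambda f$ reaches a new maximum at a point where $z$ is large. There $\nabla z=\lambda z\nabla f$, so the unit vector $e=\nabla f/|\nabla f|$ satisfies $A(e,e)\ge(\lambda-C)z$. As $H\le C$,
\[
|A|^2\ge A(e,e)^2+\frac{(A(e,e)-H)^2}{n-1}\ge\frac n{n-1}(\lambda-C)^2z^2 .
\]
On the other hand,
\[
0\le\cD(\log z-\lambda f)\le-|A|^2+C|A|z+(\lambda^2+C\lambda)z^2 .
\]
These inequalities are incompatible for large $\lambda$. Thus $z$ is bounded, and the slices are uniformly spacelike. For \eqref{E:mcf} the equation is now quasilinear and uniformly parabolic, and the standard estimates \cite{Li} allow us to continue the solution.

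\textbf{Step 4.} For \eqref{E:visc} we also need a lower bound on $N$. Since $\partial F/\partial t\ge0$ and $z$ is bounded, there is $c>0$ such that
\begin{align*}
\cD(-\log N)&\le|A|^2+C-|\nabla\log N|^2,\\
\cD\log(z-\tfrac{z_0}2)&\le-(1+c)|A|^2+C(1+|A|)+|\nabla\log(z-\tfrac{z_0}2)|^2 .
\end{align*}
At a new maximum of $(z-z_0/2)/N$ the gradient terms cancel. So $|A|$ is bounded at that point, and therefore $N$ is bounded below everywhere. Now $H$ is bounded, and elliptic estimates bound the graphs in $C^{1,\alpha}$. The equation is uniformly parabolic and convex in the second derivatives, with H\"older coefficients. The $C^{2,\alpha}$ estimate for such equations \cite{Wang} and Schauder theory allow us to continue the solution.
\end{proof}

The time functions of the two flows are denoted by $T$ and $T_\kappa$. Unless stated otherwise, $N$, $\nu$ and $A$ refer to \eqref{E:mcf}, and $N_\kappa$, $\nu_\kappa$ to \eqref{E:visc}. Both $T$ and $T_\kappa$ increase at least as fast as proper time along future causal curves.

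\subsection{Area monotonicity}
Let $\mu_t=dA/\sinh^nt$ on $\Sigma_t$, so that $a(t)=\mu_t(\Sigma_t)$.

\begin{lemma}\label{L:area}
The function $a$ is non-increasing. The function $e_0:=|NA-h|+|\nabla N|+(1-N)$ satisfies
\[
\lim_{t\to\infty}\int_t^{t+1}\!\!\int_{\Sigma_s}e_0\,d\mu_s\,ds=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{E:evol},
\begin{equation}\label{E:mu}
\partial_t\mu_t=-\bH(1-N^2)\,\mu_t .
\end{equation}
So $a$ is non-increasing and $\iint(1-N)\,d\mu_t\,dt<\infty$. Also by \eqref{E:evol},
\[
\bH\,\partial_tN=\Delta N-N\big(|A^\circ|^2+\cR(\nu)\big)+\tfrac1n\bH^2N(1-N^2).
\]
Since $n\ge2$, it follows that
\[
\frac d{dt}\int N^2d\mu_t\le-\frac2{\bH}\int\big(|\nabla N|^2+N^2|A^\circ|^2\big)\,d\mu_t .
\]
Hence $\iint(|\nabla N|^2+N^2|A^\circ|^2)\,d\mu_t\,dt<\infty$. To conclude, write $NA-h=NA^\circ+(N^2\coth t-1)h$ and use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Comparison of the two flows}
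Let $W=\Sigma_{t_1}$. On $\{T\ge t_1\}$ we define
\[
c(x):=T_\kappa(x)-t_1-\tau_W(x)\ge0,\qquad e_\kappa:=N\Big(\frac{\cosh\xi}{N_\kappa}-1\Big)\ge0,
\]
where $\cosh\xi=-g(\nu,\nu_\kappa)$. Part (i) of the next lemma includes the fact that $T_\kappa$ is defined on this set. Given $\ve>0$, we call $x$ \emph{punctual} if
\[
T(x)-T_\kappa(x)\le1\qquad\text{and}\qquad c(x)\le\ve\kappa .
\]
The factor $\kappa$ in the second condition is the reason for choosing the speed \eqref{E:visc}.

\begin{lemma}\label{L:two}
Suppose that $a_\infty>0$, $0<\ve<1$ and $a(t_1)-a_\infty\le\ve^2a_\infty$. Then, for every $\kappa$:
\begin{enumerate}
\item[(i)] $T_\kappa\le T$ on $\{T\ge t_1\}$;
\item[(ii)] $\int_{t_1}^\infty\!\int e_\kappa\,d\mu_t\,dt<\infty$;
\item[(iii)] every sufficiently late unit interval contains a time $t'$ such that the non-punctual points of $\Sigma_{t'}$ have $\mu_{t'}$-measure at most $C\ve a_\infty$, where $C=C(n)$.
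\end{enumerate}
\end{lemma}

\begin{proof}
Along \eqref{E:visc}, put $\delta=\bH-H\ge0$. Then $N_\kappa\ge1-\kappa\delta\ge H/\bH$. So $\Sigma^\kappa_t$ is a supersolution of \eqref{E:mcf}, and (i) follows from the comparison principle.

Let $m$ be the density of $\mu_t$ with respect to $\mu_{t_1}$ along a flow line of \eqref{E:mcf}. By \eqref{E:mu}, $\int_{t_1}^t(1-N)\le\log(1/m)$. Along this line $\partial_tT_\kappa=N+e_\kappa$. Hence, by (i),
\[
(T-T_\kappa)+\int_{t_1}^te_\kappa=\int_{t_1}^t(1-N)\le\log(1/m),
\]
and both terms on the left are non-negative. In particular $m\le\exp(-\int_{t_1}^t e_\kappa)$, so $\int_{t_1}^\infty e_\kappa m\,dt\le1$. This gives (ii). Moreover, $T-T_\kappa>1$ implies $m<1/e$ and thus $m\le1-m$. Therefore
\[
\mu_t\{T-T_\kappa>1\}\le\int(1-m)\,d\mu_{t_1}\le\ve^2a_\infty .
\]

Define $\mu_t^\kappa$ and $m_\kappa$ in the same way for \eqref{E:visc}. Then
\[
\partial_t\log m_\kappa=N_\kappa H-\bH=-(1+\kappa\bH)N_\kappa\delta,\qquad 1-N_\kappa=\kappa N_\kappa\delta .
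\]
The flow line has length $\int N_\kappa$, so
\[
c\le\int_{t_1}^t(1-N_\kappa)\le\kappa\log(1/m_\kappa).
\]
By (i), $\Vol\{t_1\le T_\kappa\le t\}\ge\Vol\{t_1\le T\le t\}$. By Lemma \ref{L:area}, the right hand side is asymptotic to $a_\infty\int_{t_1}^t\sinh^ns\,ds$. The left hand side is at most $\int_{t_1}^t\mu^\kappa_s(\Sigma^\kappa_s)\sinh^ns\,ds$, and $\mu_s^\kappa(\Sigma_s^\kappa)$ is non-increasing. Hence $\mu_t^\kappa(\Sigma_t^\kappa)\ge a_\infty$ for all $t$.

Where $c>\ve\kappa$ we have $m_\kappa<e^{-\ve}$, and so $m_\kappa\le(1-m_\kappa)/\ve$. It follows that $\mu_t^\kappa\{c>\ve\kappa\}\le\ve a_\infty$. Using (i) once more,
\[
\Vol\{c>\ve\kappa,\ t_1\le T\le t\}\le\ve a_\infty\sinh^nt .
\]
Since $d\vol=N\sinh^nt\,d\mu_t\,dt$ and $N\to1$ on average, this gives
\[
\int_{t-1}^t\mu_s\{c>\ve\kappa\}\,ds\le C\ve a_\infty+o(1),
\]
and (iii) follows.
\end{proof}

\section{Exponential growth of the area}

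We build hypersurfaces with $H$ almost at least $n$ which reach arbitrarily late times, and then argue as in the Heintze--Karcher inequality \cite{HK}.

\begin{proof}[Proof of Theorem \ref{T:growth}]
Suppose that no Cauchy hypersurface in $J^+(V)$ has $0<H<n$. Let $b$ be large. The constants below do not depend on $b$.

\textbf{Step 1.} Choose a smooth function $\psi>0$ on $[t_0,b]$ such that
\begin{gather*}
\psi(t_0)<\min_VH,\qquad \psi(b)>\bH(b),\\
\psi<n\ \text{ on }[t_0,b-1],\qquad \psi\ge n\tanh2b\ \text{ on }[t_0+1,b].
\end{gather*}
Theorem \ref{T:BG} gives a Cauchy hypersurface $\Gamma$ between $V$ and $\Sigma_b$ with $H=\psi(T)$. By our assumption, $\Gamma$ contains a point where $T>b-1$.

\textbf{Step 2.} Let $u=\sup_{x\in\Gamma}\tau(\cdot,x)$ and $k(t)=\max_{\Sigma_t}u$. The function $k$ is continuous, and $0<k\le b$ on $[t_0+1,b-1]$. For $t$ in this interval, take a geodesic of length $k=k(t)$ from $p\in\Sigma_t$ to $x\in\Gamma$. It is normal to both hypersurfaces. Apply the second variation formula to the fields $\cosh(b+s)E_i$, where $E_1,\dots,E_n$ is a parallel orthonormal frame normal to the geodesic. Summing and using (A2), we obtain
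\[
\cosh^2(b+k)\,\big(H_\Gamma(x)-n\tanh(b+k)\big)\le\cosh^2b\;\big(H_{\Sigma_t}(p)-n\tanh b\big).
\]
The left hand side is non-negative. Hence $N(p)\ge\tanh b\tanh t\ge\tanh^2t$. Following the flow line of $p$ backwards, we get
\[
k(t-s)\ge k(t)+s\tanh^2t-o(s)\qquad\text{as }s\downarrow0 .
\]
By integration, $k(t_0+1)\ge b-C$.

\textbf{Step 3.} Choose $p\in\Sigma_{t_0+1}$ with $u(p)\ge b-C$, and let $B=I^-(p)\cap I^+(V)$. By compactness of $\Sigma_{t_0+1}$, we have $\Vol(B)\ge1/C$. Each point of $B$ is joined to $\Gamma$ by a maximizer of length in $[b-C,b]$. This maximizer ends at a point where $T\ge t_0+1$, and so $H_\Gamma\ge n\tanh2b$ there. Let $\Gamma'$ be the set of these endpoints.

Let $J(x,s)$ be the Jacobian of the past normal exponential map of $\Gamma$, set equal to zero after the cut point. For $x\in\Gamma'$ and $s\le b$, the Raychaudhuri inequality gives
\[
-\partial_s\log J\ge n\tanh(2b-s)\ge n\tanh b .
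\]
Since $b(1-\tanh b)$ is bounded, we deduce
\[
\frac1C\le\int_{\Gamma'}\int_{b-C}^bJ\,ds\,dA\le Ce^{-nb}\int_{\Gamma'}\int_0^1J\,ds\,dA\le Ce^{-nb}\,\Vol\{t_0\le T\le b\}.
\]
The last volume is at most $\int_{t_0}^ba(t)\sinh^nt\,dt$. Letting $b\to\infty$, we conclude that $a_\infty>0$.
\end{proof}

\begin{remark}
Since $\{t_0\le T\le t\}\subset\{\tau_V\le t-t_0\}$, the inequality $a_\infty>0$ implies that the monotone area ratio of \cite{CM} has a positive limit. Under the hypotheses of Theorem \ref{T:main}, the exponential rate in that upper bound is therefore always attained.
\end{remark}

\section{A monotonicity formula for past cones}

Set
\[
\beta:=\frac1{2\kappa},\qquad G(s):=(e^{-\beta s}-e^{-\beta})_+ .
\]
Then $G$ vanishes on $[1,\infty)$, and $G'\le-\beta G$ almost everywhere. Fix a point $x$ and put $t_x=T_\kappa(x)$ and $\rho=\tau(\cdot,x)$. Define
\[
\cE_x:=t_x-T_\kappa-\rho\ge0,\qquad
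\Theta_x(t):=\int_{\Sigma^\kappa_t}G(\cE_x)\,(1+\cosh\eta)\,dA,
\]
where, in this section, $\cosh\eta=-g(\nu_\kappa,Y)$. On the support of the integrand we have $\rho\ge t_x-t-1$.

\begin{proposition}[Monotonicity formula]\label{P:mono}
The function
\[
(t_1,t_x-1)\ni t\longmapsto\big(1-e^{-2(t_x-t-1)}\big)^{-n/2}\,\Theta_x(t)
\]
agrees almost everywhere with a non-decreasing function.
\end{proposition}

\begin{proof}
Let $Z=\nu_\kappa+Y$ and $\delta=\bH-H$, computed on the slices $\Sigma_t^\kappa$. Almost everywhere in $I^-(x)$,
\[
ZT_\kappa=\frac{1+\cosh\eta}{N_\kappa},\qquad Z\rho=-(1+\cosh\eta).
\]
Since $1/N_\kappa-1=\kappa\delta\ge0$, it follows that
\[
Z\cE_x=-(1+\cosh\eta)\,\kappa\delta\le-2\kappa\delta,\qquad\text{and so}\qquad Z\big(G(\cE_x)\big)\ge\delta\,G(\cE_x).
\]
We have $\operatorname{div}\nu_\kappa=H\ge n-\delta$. Together with \eqref{E:comp}, this gives
\[
\int Z\varphi\,d\vol\le\int\big(\delta+n(\coth\rho-1)\big)\varphi\,d\vol
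\]
for $\varphi=\zeta(T_\kappa)G(\cE_x)$, where $\zeta\ge0$ is any test function on $(t_1,t_x-1)$. The terms containing $\delta$ cancel. Using $d\vol=N_\kappa\,dA\,dt$ and $N_\kappa\le1$, we are left with
\[
\int\zeta'\,\Theta_x\,dt\le\frac n2\int\zeta\,\big(\coth(t_x-t-1)-1\big)\,\Theta_x\,dt .
\]
This is the claim in distributional form.
\end{proof}

For small $\kappa$, the initial value is at least almost Euclidean.

\begin{lemma}\label{L:laplace}
Let $\ve$ be small and $\tanh t_1\ge1-\ve$. If $\kappa$ is small enough, then every punctual point $x$ with $T(x)\ge2t_1+3$ satisfies
\[
\int_WG(\cE_x)\,dA\ge(1-C\ve)\Big(\frac\pi\beta\Big)^{n/2},\qquad C=C(n).
\]
\end{lemma}

\begin{proof}
Let $\gamma_p$ be a maximizer from $W$ to $x$, with unit speed and initial point $p$. The function $T(\gamma_p(s))-t_1-s$ is non-decreasing, and at $x$ it equals $(T-T_\kappa+c)(x)\le2$. So $\gamma_p$ is defined on $[0,t_1+1]$, maximizes the time separation from $W$ there, and maps this interval into $\{T\le2t_1+3\}$. The points $p\in W$ whose normal geodesic has these three properties form a compact set $K$, which does not depend on $\kappa$.

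For $p\in K$, consider the function $\varphi_p=t_1-\tau(\cdot,\gamma_p(t_1))$ on $W$. It is smooth in a ball around $p$, with radius and bounds uniform in $p\in K$. It is non-negative and vanishes at $p$. By \eqref{E:ric},
\[
\Delta\varphi_p(p)\le H(p)+n\coth t_1\le2n\coth t_1 .
\]
In normal coordinates $y$ on a smaller uniform ball, we have $dA\ge(1-\ve)\,dy$ and
\[
\varphi_p\le\tfrac12\big(\nabla^2\varphi_p(p)+\ve I\big)(y,y).
\]
By the inequality of arithmetic and geometric means, this positive matrix has determinant at most $(2\coth t_1+\ve)^n$.

The reverse triangle inequality gives $\cE_x\le c(x)+\varphi_p$ on the ball, and $\beta c(x)\le\ve/2$. Thus $G(\cE_x)\ge e^{-\ve/2}e^{-\beta\varphi_p}-e^{-\beta}$ there. For large $\beta$, the claim follows by evaluating the Gaussian integral.
\end{proof}

For a future unit vector $v$ at $x$, follow the geodesic with final velocity $v$ backwards until it meets $\Sigma^\kappa_{t_x-s}$. Let $\rho_s(v)$ be the length of this segment and $j^s(v)$ its value of $j$. Choose $s_0\ge3$ with $e^{-2(s_0-1)}\le\ve$.

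We have $2\le1+\cosh\eta\le2\cosh\eta$, and $G(\cE_x)$ is continuous. Hence Proposition \ref{P:mono}, Lemma \ref{L:laplace} and \eqref{E:polar} give the following lower bound. For every sufficiently late punctual point $x$ and almost every $s\in[s_0,s_0+1]$,
\begin{equation}\label{E:key}
\int G\big(s-\rho_s(v)\big)\,j^s(v)\,\sinh^n\rho_s(v)\,dv\ge(1-C\ve)\Big(\frac\pi\beta\Big)^{n/2}.
\end{equation}

\section{The cosmic no-hair theorem}

In this section $a_\infty>0$. The symbol $o(1)$ refers to $t\to\infty$, with all other parameters fixed.

\subsection{Most geodesics are redshifted as in de Sitter space}
Every inextendible timelike geodesic crosses all the slices $\Sigma_t$, so we can parametrize it by $T$. Write its unit velocity as $\cosh\eta\,\nu+P$, with $P$ tangent to the slice and $|P|=\sinh\eta$. The element of proper time is $N\,dt/\cosh\eta$.

The geodesic equation is a time-dependent Hamiltonian system on $T^*V$. By Liouville's theorem, the measure
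\[
d\sL=dP\,dA=\sinh^nt\;dP\,d\mu_t
\]
on the set of geodesics does not depend on the slice $\Sigma_t$ used to define it.

Fix $S_*,R_*>0$ and let $I=[t-S_*,t+S_*]$. We call a geodesic \emph{admissible} if $\min_I|P|\le R_*$. A geodesic which has length at least $\ell$ over $I$ is admissible as soon as $R_*\ge2S_*/\ell$. Let
\[
e=e_0+e_\kappa+\sqrt{e_\kappa},\qquad \omega(t)=\Big(e^{-t}+\int_I\int e\,d\mu_s\,ds\Big)^{1/2}.
\]
By Lemmas \ref{L:area} and \ref{L:two}, $\omega(t)\to0$. We call an admissible geodesic \emph{regular} if $\int_Ie\le\omega(t)$ along it.

\begin{lemma}\label{L:regular}
The admissible geodesics which are not regular have $\sL$-measure $o(\sinh^nt)$. Regular geodesics have the following properties, uniformly on $I$:
\begin{enumerate}
\item[(i)] $|P|$ is bounded, and $|P(s)|=e^{t-s}|P(t)|+o(1)$;
\item[(ii)] the proper time between two slices differs by $o(1)$ from its value for the de Sitter geodesic with momentum $|P(t)|$ at the corresponding time;
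\item[(iii)] $T-T_\kappa$ varies by $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D_\nu\nu=\nabla N/N$, we have
\[
\frac{d}{dt}\cosh\eta=-\frac{NA(P,P)}{\cosh\eta}-\langle P,\nabla N\rangle,
\]
and therefore
\begin{equation}\label{E:P}
\Big|\frac{d|P|}{dt}+|P|\Big|\le(1+|P|)\,e_0 .
\end{equation}
By Gronwall's lemma there is $K=K(S_*,R_*)$ with the following property. Starting from a time at which $|P|\le R_*$, and moving in either direction in $I$, we have $|P|\le K$ as long as the integral of $e$ is at most $1$. So, for large $t$, an admissible geodesic which is not regular satisfies $\int_Ie\,1_{\{|P|\le K\}}\ge\omega$. By the invariance of $\sL$,
\[
\int\Big(\int_Ie\,1_{\{|P|\le K\}}\,ds\Big)d\sL\le CK^n\int_I\int e\,dA\,ds\le C\omega^2\sinh^nt .
\]
Markov's inequality gives the first claim.

Property (i) follows from \eqref{E:P}. Property (ii) follows from (i) and $\int_I(1-N)\le\omega$. Finally, along any timelike geodesic,
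\[
\Big|\frac{dT_\kappa}{dt}-1\Big|\le\Big|\frac{N\cosh\xi}{N_\kappa}-1\Big|+\frac{N\sinh\xi}{N_\kappa}\le(1-N)+e_\kappa+\sqrt{e_\kappa(e_\kappa+2)}\le2e,
\]
which gives (iii).
\end{proof}

Each time we use this lemma, the geodesics involved have bounded momentum at some time, or length bounded below, in a window of bounded size. So they are admissible for suitable $S_*$ and $R_*$. Consequently, those which are not regular contribute $o(1)$ to the integral of a bounded function against $dP\,d\mu_t$.

\subsection{Asymptotic equality in Bishop's inequality}
Let $j[s,s']$ denote the value of $j$ on the part of a geodesic between $\Sigma_s$ and $\Sigma_{s'}$.

\begin{proposition}\label{P:bishop}
For all $R,S>0$,
\[
\lim_{t\to\infty}\int_{\Sigma_t}\int_{|P|\le R}\big(1-j[t-S,t+S]\big)\,dP\,d\mu_t=0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 0: choice of the parameters.} Put
\[
R'=e^{S+2}R+2,\qquad \vartheta=\frac{R'}{1+\sqrt{1+R'^2}}\in(\tfrac12,1).
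\]
Fix a small $\ve>0$. Choose $t_1$ as in Lemmas \ref{L:two} and \ref{L:laplace}. Then choose $\kappa$ small, and finally $s_0$ large. Set
\[
\sigma_1=s_0-1,\qquad P_1=\beta^{-1/2}e^{-s_0-1},\qquad r=d_{\sigma_1}(P_1).
\]
From the formula for $d_\sigma$,
\begin{equation}\label{E:r}
\tfrac14P_1e^{2\sigma_1}\le r\le P_1e^{2\sigma_1}=\beta^{-1/2}e^{\sigma_1-2}.
\end{equation}
The numbers $\sigma$ with $\vartheta^{1/2}\le re^{-\sigma}\le\vartheta^{1/3}$ form an interval $\mathcal J$ of length less than $1$. Let $\bar\sigma$ be its left endpoint. By \eqref{E:r}, $\mathcal J$ lies below $\sigma_1$ if $\kappa$ is small. For fixed $\kappa$, we have $r\to\infty$ as $s_0\to\infty$. So we may assume that
\[
\bar\sigma\ge2S+1+R'^2,\qquad r<e^{\bar\sigma}-1 .
\]
For large $t$, choose $t'\in[t-S+\bar\sigma-1,\ t-S+\bar\sigma]$ as in Lemma \ref{L:two}(iii). Until Step 3, a geodesic is labelled by its position $x\in\Sigma_{t'}$ and its momentum $P$ at $x$. We write $j_\sigma=j[t'-\sigma,t']$ and $\mu=\mu_{t'}$. The constants $C$ depend only on $n$.

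\textbf{Step 1: slow geodesics.} We claim that
\begin{equation}\label{E:slow}
\int_{\Sigma_{t'}}\int_{|P|\le P_1}(1-j_{\sigma_1})\,dP\,d\mu\le C\ve\,P_1^n\,a_\infty+o(1).
\end{equation}
By Fubini's theorem, there is $s\in[s_0,s_0+1]$ such that \eqref{E:key} holds for almost every punctual $x\in\Sigma_{t'}$. We integrate it over these points, whose measure is at least $(1-C\ve)a_\infty$.

A segment which contributes to \eqref{E:key} has length between $s-1$ and $s$. On it, $T\ge T_\kappa\ge t_x-s\ge t'-s-1$. So the geodesic is admissible, and up to an error $o(1)$ we may assume that it is regular. By Lemma \ref{L:regular}, the segment then starts at $T=t'-s+o(1)$. Hence $j^s\le j_{\sigma_1}$ and, setting $Q=e^sP$,
\[
s-\rho_s=E_s(Q)+o(1),\qquad E_s(Q):=\int_0^s\Big(1-\frac1{\sqrt{1+e^{-2\sigma}|Q|^2}}\Big)d\sigma .
\]
Moreover $\sinh^n\rho_s\,dv\le2^{-n}e^{ns}dP=2^{-n}dQ$. Therefore
\begin{equation}\label{E:lower}
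(1-C\ve)\Big(\frac{4\pi}\beta\Big)^{n/2}a_\infty\le\int_{\Sigma_{t'}}\int_{\R^n}G(E_s(Q))\,j_{\sigma_1}\,dQ\,d\mu+o(1).
\end{equation}
The function $E_s$ increases with $|Q|$. It is at least $1$ for $|Q|\ge2e^2$, and
\[
(1-e^{-2s})(1-|Q|^2)\frac{|Q|^2}4\le E_s(Q)\le\frac{|Q|^2}4 .
\]
So, for $\beta$ large in terms of $\ve$,
\[
\int_{\R^n}G(E_s)\,dQ\le(1+C\ve)\Big(\frac{4\pi}\beta\Big)^{n/2},\qquad G(E_s)\ge\frac12\quad\text{for }|Q|\le\beta^{-1/2}.
\]
We integrate the first inequality against $\mu$ and subtract \eqref{E:lower}. Since $j_{\sigma_1}\le1$ and $a(t')\to a_\infty$, we obtain
\[
\int_{\Sigma_{t'}}\int_{|Q|\le\beta^{-1/2}}(1-j_{\sigma_1})\,dQ\,d\mu\le C\ve\beta^{-n/2}a_\infty+o(1).
\]
This implies \eqref{E:slow}.

\textbf{Step 2: transport by the expansion.} Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,\vartheta r^2]$ and to $0$ on $[r^2,\infty)$. For $x\in\Sigma_{t'}$ and $p\in\Sigma_{t'-\sigma}$, put $\rho=\tau(p,x)$ and
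\[
\mathsf D(p,x):=2e^\sigma(\cosh\sigma-\cosh\rho).
\]
By \eqref{E:model}, in de Sitter space this is the squared comoving distance between $p$ and $x$. For $\sigma\in[\bar\sigma,\sigma_1]$ define
\[
\cV(\sigma):=\int_{\Sigma_{t'}}\int_{\Sigma_{t'-\sigma}}\chi(\mathsf D)\,e^{n\sigma}\,dA(p)\,d\mu(x).
\]
Since $r<e^{\bar\sigma}-1$, the length $\rho$ is bounded away from zero on the support of the integrand. So the integrand is Lipschitz in $p$ and $\sigma$, and the maximizers from $p$ to $x$ are admissible.

We claim that $\cV$ is constant up to $o(1)$. As $p$ moves forward along a flow line, $\sigma$ decreases at unit rate and $\partial_t\rho=-N\cosh\eta$. Thus, almost everywhere,
\[
\partial_t\mathsf D=2e^\sigma\big(N\sinh\rho\cosh\eta+\cosh\rho-e^\sigma\big),\qquad \partial_t(e^{n\sigma}dA)=(NH-n)\,e^{n\sigma}dA .
\]
For almost every $\sigma$, formula \eqref{E:polar} gives $dA\le\sinh^n\sigma\,dP/\cosh\eta$ on the relevant set. Hence the total variation of $\cV$ is bounded by a constant, independent of $t$, times
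\[
\iint\Big(\int_{\bar\sigma}^{\sigma_1}\frac{|N\sinh\rho\cosh\eta+\cosh\rho-e^\sigma|+|NH-n|}{\cosh\eta}\,d\sigma\Big)\,dP\,d\mu .
\]
Here the outer integral is over admissible geodesics, and $\rho$ is the length of the geodesic between $\Sigma_{t'-\sigma}$ and $\Sigma_{t'}$. The inner integrand is bounded, so the geodesics which are not regular contribute $o(1)$. Along a regular geodesic the inner integral is $o(1)$. This follows from Lemma \ref{L:regular}, the second identity in \eqref{E:model}, and $NH=N^2\bH$. The claim is proved.

In the same way, \eqref{E:polar}, \eqref{E:model} and Lemma \ref{L:regular} give
\begin{equation}\label{E:V}
\cV(\sigma)\ge\iint\chi(d_\sigma^2)\,j_\sigma\,w_\sigma\,dP\,d\mu+o(1),
\end{equation}
uniformly in $\sigma$. Equality holds if, for almost every $x$, the cut locus of $x$ meets $\Sigma_{t'-\sigma}$ in a set of zero area. By Fubini's theorem, this is the case for some $\sigma_2\in\mathcal J$.

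We compare \eqref{E:V} at $\sigma_1$ and at $\sigma_2$. By \eqref{E:w}, the integral $\int\chi(d_\sigma^2)w_\sigma\,dP$ is the same for the two values. Therefore
\[
\iint\chi(d_{\sigma_2}^2)(1-j_{\sigma_2})\,w_{\sigma_2}\,dP\,d\mu\le\iint\chi(d_{\sigma_1}^2)(1-j_{\sigma_1})\,w_{\sigma_1}\,dP\,d\mu+o(1).
\]
On the right, the integrand vanishes for $|P|>P_1$, and $w_{\sigma_1}\le e^{2n\sigma_1}$. By \eqref{E:slow} and \eqref{E:r}, the right hand side is at most $C\ve r^na_\infty+o(1)$.

On the left, put $Q=e^{\sigma_2}P$ and consider $|Q|\le R'$. There $d_{\sigma_2}\le\vartheta e^{\sigma_2}\le\vartheta^{1/2}r$, so $\chi=1$. Also $\ell_{\sigma_2}\ge\sigma_2-R'^2/4$. Hence $w_{\sigma_2}\,dP\ge c\,e^{n\sigma_2}dQ\ge c\,r^n\,dQ$, with $c=c(n,R')>0$. We conclude that
\begin{equation}\label{E:fast}
\int_{\Sigma_{t'}}\int_{|Q|\le R'}(1-j_{\sigma_2})\,dQ\,d\mu\le C(n,R')\,\ve\,a_\infty+o(1).
\end{equation}

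\textbf{Step 3: conclusion.} By construction, $t-S-2\le t'-\sigma_2\le t-S$ and $t'\ge t+S$. Hence $j[t-S,t+S]\ge j_{\sigma_2}$. A regular geodesic with momentum at most $R$ on $\Sigma_t$ satisfies $|Q|\le e^{S+2}R+o(1)\le R'$. Finally,
\[
\frac{d\sL}{\sinh^nt}=e^{-n\sigma_2}\frac{\sinh^nt'}{\sinh^nt}\,dQ\,d\mu\le C\,dQ\,d\mu .
\]
By \eqref{E:fast}, the upper limit of the integral in the statement is at most $C(n,R')\,\ve\,a_\infty$. Since $R'$ does not depend on $\ve$, the proof is complete.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
Fix $R>1$ and let $S=R+2$. We apply Lemma \ref{L:regular} with $S_*=S$ and any fixed choice of $t_1$ and $\kappa$. Take $R_*\ge1$ so large that every geodesic of length at least $1/R$ over $I$ is admissible, and so is every geodesic whose momentum on $\Sigma_t$ is that of a de Sitter geodesic from $o$ to $U_R(o)$.

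Regular geodesics have bounded momentum. So, by Proposition \ref{P:bishop}, there is a function $\omega'(t)\to0$ with the following property. Call a geodesic \emph{good} if it is regular and $j[t-S,t+S]\ge1-\omega'(t)$. Then the admissible geodesics which are not good have $\sL$-measure $o(\sinh^nt)$.

Consider the part of a good geodesic on which $|T-t|\le R+1$. It can be prolonged at both ends, within $|T-t|\le S$, by a proper time which is bounded below. So Lemma \ref{L:jacobi} applies to it, with base point on $\Sigma_t$, in both time directions.

\emph{Proof of} (2). By Markov's inequality, there is a subset of $\Sigma_t$ of $\mu_t$-measure $o(1)$ outside of which the following holds: the momenta at $p$ which are admissible but not good have measure $o(1)$. Fix such a point $p$. Let $B$ be the set of points of $U_R(p)$ which lie on a good geodesic through $p$. These geodesics are maximizing and free of cut points on $U_R(p)$.

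By Lemma \ref{L:regular}(ii), $\Phi_p$ is defined on $B$, and $T-t$ differs by $o(1)$ from the time coordinate of the image. By the Gauss lemma, in polar normal coordinates at $p$ the metric is $-ds^2+|\cA(s)\,\cdot\,|^2$. In de Sitter space the same formula holds with $\cA(s)=\sinh s\,I$. Hence Lemma \ref{L:jacobi} gives $|(\Phi_p)_*g-g_\dS|=o(1)$ on $\Phi_p(B)$.

Every point of $U_R(p)\setminus B$ lies on a maximizer through $p$ of length at most $R$, which is admissible but not good. Since $j\le1$, these points have volume $o(1)$. Every point of $U_R(o)\setminus\Phi_p(B)$ either corresponds to a geodesic which is admissible but not good, or has time coordinate within $o(1)$ of $\pm R$. These points also have volume $o(1)$. So $p$ is $(R,\ve)$-de Sitter for large $t$. Since $a_\infty>0$, conclusion (2) follows.

\emph{Proof of} (3). The product of $d\sL$ with the proper time along the geodesics is $dv\,d\vol$. The first estimate in Lemma \ref{L:jacobi} therefore gives
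\[
\int_{\{t\le T\le t+1\}}\int_{|P|\le1}\min\{1,\cR(v)\}\,dv\,d\vol=o(\sinh^nt).
\]
By Lemma \ref{L:area}, the slab $\{t\le T\le t+1\}$ has volume comparable to $\sinh^nt$. So, for each $\ve>0$, at all but a vanishing fraction of its points we have $\cR(v)\le\ve$ on at least half of $\{|P|\le1\}$.

Now $\cR$ is the restriction of the quadratic form $\Ric-ng$ to the unit hyperboloid. A non-zero quadratic form vanishes only on a null subset of the hyperboloid. By compactness of the unit sphere in the space of quadratic forms, we get $|\Ric-ng|\le C(n)\ve$ at those points. Finally, $\sT$ is the trace reversal of $\Ric-ng$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By \eqref{E:gauss} and the weak energy condition, a Cauchy hypersurface with $0<H<n$ would have positive scalar curvature. It would be diffeomorphic to $V$, which is excluded. So Theorem \ref{T:growth} gives (1), and Theorem \ref{T:rigid} gives (2) and (3).
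\end{proof}

\end{document}
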